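\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Known}{{\tt DoubleCopies}}
\newcommand{\Wake}{{\tt RisingLevels}}
\newcommand{\Adapt}{{\tt ElectAndResolve}}

\begin{document}

\title{Explicit Contention Resolution in Asynchronous Shared Channels\\ with Nearly Linear Latency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $k$ stations join a shared channel at arbitrary times, with no global clock and no collision detection, and that each of them has to transmit alone. Randomized protocols do this with latency nearly linear in $k$. Deterministic protocols with such latency are known to exist, but only through the probabilistic method. Explicit ones have needed time quadratic in $k$, even for the \emph{wake-up} problem of obtaining a single successful transmission. This gap goes back to the work of G\k{a}sieniec, Pelc and Peleg in 2000.

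We close it up to polylogarithmic factors. Let $W$ be the total length of the contenders' identifiers, so that $W=O(k\log n)$ for identifiers in $\{1,\ldots,n\}$. We give three explicit deterministic protocols that take $W\polylog W$ rounds: a non-adaptive contention resolution protocol for known contention, a non-adaptive wake-up protocol, and an adaptive contention resolution protocol. The last two know neither $k$ nor $n$. Known lower bounds show that all three are optimal up to the polylogarithmic factor, and that the first cannot dispense with its knowledge. We also obtain an explicit nearly linear wake-up protocol for multi-hop radio networks.

The main tool is an explicit disperser, with polylogarithmic degree, that remains a disperser when an adversary translates the neighbourhood of each vertex by a separate amount.
\end{abstract}

\section{Introduction}

De Marco, Kowalski and Stachowiak~\cite{DKS} asked how an asynchronous start, knowledge of the contention, and adaptivity affect the use of a shared channel. They showed that randomized stations reach linear latency if they know the number of contenders or may adapt to what they hear. In a companion paper~\cite{DKSdet} they showed that stations with identifiers can do almost as well without randomness. Those deterministic schedules are obtained by showing that a random table works, and no efficient way to produce or verify such a table is known. Can nearly linear latency be achieved by a deterministic protocol that one can actually write down? We show that it can.

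We use the model of~\cite{DKS}, with identifiers in place of coins.

\paragraph{Stations.}
Each station has its own identifier (ID), a positive integer. A set $X$ of $k$ stations is activated over time, each station once and with one packet. The \emph{size} $w(u)$ of an ID $u$ is its number of binary digits, rounded up to a power of two. For a set of IDs we write $w(Y)=\sum_{u\in Y}w(u)$. We measure contention by $w(X)$. If all IDs are at most $n$, where $n\ge2$, then $w(X)=O(k\log n)$.

\paragraph{Communication and feedback.}
Time consists of rounds, in each of which an active station transmits or listens. A transmission is \emph{successful} if no other station transmits in that round. In that case the listeners receive the message and the sender receives an acknowledgement. Listeners cannot tell a collision from silence.

\paragraph{Contention resolution and wake-up.}
\emph{Contention resolution} requires every station of $X$ to transmit its packet successfully. \emph{Wake-up} requires one successful transmission.

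\paragraph{Algorithms.}
In a \emph{non-adaptive} algorithm a station follows a schedule determined by its ID and its input. It stops when it is acknowledged. In an \emph{adaptive} algorithm it may react to messages, send one-bit control messages, and stay active after its packet has been delivered. An algorithm is \emph{explicit} if one deterministic program computes the action of station $u$ in its round $t$ in time polynomial in $w(u)$, in $t$, and in the contention bound if one is supplied.

\paragraph{Timing and adversary.}
There is no global clock. A station \emph{starts} in the round after its activation and counts rounds from then on. In the \emph{static} scenario all stations start together. We work in the \emph{dynamic} scenario, where an adversary who knows the algorithm chooses $X$ and all the starting times.

\paragraph{Metrics.}
The \emph{latency} is the largest number of rounds between the activation of a station and the delivery of its packet. The \emph{delay} of a wake-up algorithm is the number of rounds between the first activation and the first success. We write $\tO(x)$ for $O(x\log^{C}(2x))$, where $C$ is an absolute constant.

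\subsection{Previous work and our contribution}

In the static scenario, Koml\'os and Greenberg~\cite{KG} proved that non-adaptive schedules of length $O(k+k\log(n/k))$ exist. Even the first success needs $\Omega(k\log(n/k))$ rounds~\cite{CMS}. This also holds for adaptive algorithms, since nothing is heard before that success. Explicit static schedules of length $k\polylog n$ were built from dispersers by Indyk~\cite{Ind}; see also~\cite{Kow}.

The dynamic scenario has resisted such constructions. G\k{a}sieniec, Pelc and Peleg~\cite{GPP} showed that wake-up is possible with delay $O(n\log^2n)$, whereas their explicit schedule takes $O(n^2\log n)$ rounds. Indyk~\cite{Ind} reached delay $O(n^{1+\epsilon})$ with a construction that takes quasi-polynomial time. Wake-up schedules became known as \emph{radio synchronizers}~\cite{CGK}, and as \emph{universal} ones when they do not depend on $k$~\cite{CK}. Universal synchronizers exist with delay $O(k\log k\log n)$~\cite{CGKR}, and even $O(k\log k\log n/\log\log k)$~\cite{CD}. The explicit synchronizers of~\cite{CK,CGKR} have delay $k^2\polylog n$.

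For contention resolution, latency $O(k\log k\log n)$ is possible non-adaptively when $k$ is known, and adaptively when it is not~\cite{DKSdet}. Both results are non-constructive. Non-adaptive algorithms that do not know $k$ need latency $\Omega(k^2/\log k)$~\cite{DKSdet}. That paper singles out explicit construction as a long-standing difficulty, and quotes $O(n^{3/2}\log n)$ as the best constructive wake-up bound in terms of $n$ alone. We know of no earlier explicit bound that is nearly linear, in $k$ or in $n$, for any of these dynamic problems.

\begin{table}[t]
\centering\footnotesize
\begin{tabular}{|c|l|c|c|c|}
\hline
\textbf{scenario} & \textbf{setting} & \textbf{non-constructive} & \textbf{explicit, earlier} & \textbf{explicit, here}\\
\hline
static & non-adaptive & $O(k\log(2n/k))$ \cite{KG} & $k\polylog n$ \cite{Ind,Kow} & \\
\hline
dynamic & non-adaptive, $k$ known & $O(k\log k\log n)$ \cite{DKSdet} & $k^2\polylog n$ \cite{AGM} & $\boldsymbol{\tO(k\log n)}$\\
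dynamic & wake-up, $k$ unknown & $O\big(\frac{k\log k\log n}{\log\log k}\big)$ \cite{CD} & $k^2\polylog n$ \cite{CGKR} & $\boldsymbol{\tO(k\log n)}$\\
dynamic & adaptive, $k$ unknown & $O(k\log k\log n)$ \cite{DKSdet} & $k^2\polylog n$ \cite{CGKR,Kow} & $\boldsymbol{\tO(k\log n)}$\\
\hline
\end{tabular}
\caption{Deterministic bounds for $k$ stations with IDs in $\{1,\ldots,n\}$. The lower bound $\Omega(k\log(n/k))$ of~\cite{CMS} applies to every row.}
\label{tab:results}
\end{table}

\paragraph{Our contribution.}
We give the following explicit deterministic algorithms (see Table~\ref{tab:results}).
\begin{itemize}
\item A non-adaptive algorithm that, given a bound $W\ge w(X)$, resolves contention with latency $\tO(W)$ (Theorem~\ref{t:known}).
\item A universal synchronizer with delay $\tO(w(X))$, in which a station knows only its own ID (Theorem~\ref{t:wake}). It wakes up an $n$-node multi-hop radio network in $\tO(n)$ rounds (Corollary~\ref{c:multi}). The earlier explicit bound was $n\Delta\polylog n$ for maximum in-degree $\Delta$~\cite{CGKR}.
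\item An adaptive algorithm that resolves contention with latency $\tO(w(X))$, in which again a station knows only its own ID (Theorem~\ref{t:adapt}).
\end{itemize}
Since $\log n\le(1+\log k)\log(2n/k)$, each bound exceeds the optimum by a factor polylogarithmic in that optimum. Thus an asynchronous start costs explicit protocols only a polylogarithmic factor. The exponent of this factor is a large constant, and we do not improve the non-constructive bounds.

\paragraph{Our approach and technical contribution.}
Indyk's static schedule uses a disperser to spread the stations over $m$ frames. Some occupied frame then contains few stations, and a short superimposed code~\cite{KS} separates them. We keep this outline. The obstacle is that the adversary now translates the frames of every station. Restricting attention to stations with a common shift keeps only a $1/m$ fraction of them, which is a quadratic loss.

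We therefore construct a disperser that tolerates the translations (Theorem~\ref{t:disp}). The key step adds a hash of the ID to the shift one digit at a time. Its analysis conditions on the \emph{low} digits of the sum and the \emph{high} digits of the shift. Together with a carry these take only $\log m+1$ bits, and they leave the ID as the only unknown. This step needs a long seed. We draw that seed from the ID itself after guessing a splitting point, an idea of Nisan and Ta-Shma~\cite{NT}. The entropy left over is recovered by repeated extraction~\cite{WZ} and lossless condensing~\cite{TUZ}.

The protocols then keep the load on the channel in the range where the disperser applies. Raising a station's activity with its age when the contention is known follows~\cite{DKS,DKSdet}. Lowering it when the contention is unknown follows~\cite{JS,CGKR}.

\subsection{Related works}

Schedules that tolerate shifts are also studied as protocol sequences and cyclically permutable codes~\cite{AGM}, and recently as ultra-resilient superimposed codes~\cite{DK25}. These isolate every station without using acknowledgements, and their length is quadratic in $k$. Czumaj and Davies~\cite{CDblind} gave non-constructive wake-up algorithms that know no network parameters. The effect of a global clock is studied in~\cite{DK15} for deterministic protocols and in~\cite{Cai} for randomized ones.

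\subsection{Structure of the paper}

Section~\ref{s:prelim} states the two external results we use. Section~\ref{s:disp} constructs the disperser, and Section~\ref{s:signals} turns it into transmission patterns. Sections~\ref{s:known}, \ref{s:wake} and~\ref{s:adapt} present the three algorithms.

\section{Technical preliminaries}\label{s:prelim}

\subsection{Conventions and notation}

Logarithms are binary. We identify $\Z_m$ with $\{0,\ldots,m-1\}$. Two distributions are \emph{$\epsilon$-close} if their statistical distance is at most $\epsilon$. In the analysis, rounds are numbered by a reference clock that the stations cannot see.

\subsection{Extractors and expanders}

Both of the following results are due to Guruswami, Umans and Vadhan.

\begin{fact}[{\cite[Theorem 1.5]{GUV}}]\label{f:ext}
For all integers $\nu\ge2$ and $1\le\ell\le\nu/2$ and every $\epsilon\in(0,1/2)$, there is a map $\Ext:\bits^\nu\times\bits^d\to\bits^\ell$ with $d=O(\log(\nu/\epsilon))$, computable in time polynomial in $\nu$ and $\log(1/\epsilon)$, with the following property. If $v$ is uniform on a set of at least $2^{2\ell}$ strings, and $y$ is uniform and independent of $v$, then $\Ext(v,y)$ is $\epsilon$-close to uniform.
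\end{fact}

\begin{fact}[{\cite[Theorem 3.3]{GUV}}, with $h=2$]\label{f:exp}
Let $\nu,\kappa\ge1$ be integers and let $q>\nu\kappa$ be a power of two. There are maps $g_y:\bits^\nu\to\bits^{\kappa\log q}$, for $y\in\bits^{\log q}$, computable in time polynomial in $\nu$, $\kappa$ and $\log q$, such that
\[
\sum_y|g_y(S)|\ \ge\ (q-\nu\kappa)\,|S|\qquad\text{for every $S\subseteq\bits^\nu$ with $|S|\le2^\kappa$.}
\]
\end{fact}

\section{A disperser that tolerates shifts}\label{s:disp}

\begin{definition}
A \emph{$(\nu,\mu,\kappa,\epsilon)$-shift disperser} assigns a set $\Gamma(v)\subseteq\Z_{2^\mu}$ to each $v\in\bits^\nu$ so that
\[
\Big|\bigcup_{v\in S}\big(s(v)+\Gamma(v)\big)\Big|\ \ge\ (1-\epsilon)\,2^\mu
\]
for every $S\subseteq\bits^\nu$ with $|S|\ge2^\kappa$ and every function $s:S\to\Z$. Sums are taken modulo $2^\mu$. The \emph{degree} is $\max_v|\Gamma(v)|$. The disperser is \emph{explicit} if $\Gamma(v)$ can be listed in time polynomial in $\nu$.
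\end{definition}

This section proves the following theorem.

\begin{theorem}\label{t:disp}
There is an integer $c\ge1$ such that, for all integers $\nu\ge2$ and $0\le\mu\le\nu$, there is an explicit $(\nu,\mu,\mu,1/2)$-shift disperser of degree at most $\nu^c$.
\end{theorem}

Throughout the section, $\nu_0$ is a sufficiently large constant. We begin with a hash function that has a long seed. In the next lemma the same string $v$ may occur with many different shifts $s$, which we will need afterwards.

\begin{lemma}\label{l:long}
Let $\nu>\nu_0$, $1\le\mu\le\nu$ and $b=\lceil\sqrt\nu\,\rceil$. There is a polynomial-time map $H:\bits^\nu\times\bits^\lambda\to\Z_{2^\mu}$, with $1\le\lambda=O(\sqrt\nu\log\nu)$, that has the following property. Let $P\subseteq\Z_{2^\mu}\times\bits^\nu$ have at least $2^{\mu+3b}$ elements. If $(s,v)$ is uniform on $P$, and $z$ is uniform and independent of it, then $s+H(v,z)$ is $\frac1{2\nu}$-close to uniform.
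\end{lemma}

\begin{proof}
Divide the $\mu$ bit positions into $t\le b$ consecutive \emph{digits} of at most $b$ bits each, numbered from the least significant one. Take $\Ext$ from Fact~\ref{f:ext} with $\ell=b$ and $\epsilon=\nu^{-2}$. The seed $z=(z_1,\ldots,z_t)$ consists of $t$ seeds for $\Ext$. The $j$th digit of $H(v,z)$ is $\Ext(v,z_j)$, truncated to the width of that digit.

Write $s_j$ and $o_j$ for the $j$th digits of $s$ and of $s+H(v,z)$. Let $\gamma_j\in\bits$ be the carry into digit $j$ in this addition. Fix $j$ and $z_1,\ldots,z_{j-1}$, and partition $P$ into classes according to the value of
\[
(o_1,\ldots,o_{j-1},\ \gamma_j,\ s_j,\ldots,s_t).
\]
This value does not depend on $z_j,\ldots,z_t$, and it has $\mu+1$ bits. So the classes with fewer than $2^{2b}$ elements have total probability at most $2^{\mu+1+2b}/|P|\le2^{1-b}$.

Within a class, $v$ determines $s$. Indeed, the high digits of $s$ are fixed, and its low $j-1$ digits are obtained by subtracting the low part of $H(v,z)$ from the fixed low part of the sum. Hence, conditioned on a class with at least $2^{2b}$ elements, $v$ is uniform on at least $2^{2b}$ strings. In that class $o_j$ is the truncation of $\Ext(v,z_j)$ translated by the constant $s_j+\gamma_j$. It is therefore $\nu^{-2}$-close to uniform.

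Now average over the classes and over $z_1,\ldots,z_{j-1}$. The tuple $(o_1,\ldots,o_j)$ is $(\nu^{-2}+2^{1-b})$-close to $(o_1,\ldots,o_{j-1})$ followed by an independent uniform digit. By the triangle inequality, $(o_1,\ldots,o_t)$ is within distance $b(\nu^{-2}+2^{1-b})\le\frac1{2\nu}$ of uniform.
\end{proof}

There are too many long seeds to try them all. We obtain the seed from the string $v$ instead.

\begin{lemma}\label{l:stage}
For $\nu>\nu_0$ and $1\le\mu\le\nu$, there is an explicit $(\nu,\mu,\mu+\nu^{2/3},1/\nu)$-shift disperser of degree $\nu^{O(1)}$.
\end{lemma}

\begin{proof}
Take $H$, $\lambda$ and $b$ from Lemma~\ref{l:long}. Let $\Ext'$ be the map of Fact~\ref{f:ext} with $\ell=\lambda$ and $\epsilon=\frac1{2\nu}$. Let $v^{[j]}$ be $v$ with all bits after the first $j$ replaced by zeros. Define
\[
\Gamma(v)=\big\{H\big(v^{[j]},\Ext'(v,y)\big)\ :\ 0\le j<\nu,\ y\text{ a seed of }\Ext'\big\}.
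\]
This set has size $\nu^{O(1)}$ and can be listed in polynomial time.

Fix $S$ with $|S|\ge2^{\mu+\nu^{2/3}}$, and fix shifts $s(v)$, reduced modulo $2^\mu$. For $0\le j\le\nu$, partition $S$ into \emph{$j$-classes} according to the label $(s(v),v^{[j]})$. Call a class \emph{large} if it has at least $2^{2\lambda}$ elements. No $\nu$-class is large. At most $2^{\mu+2\lambda}\le|S|/2$ strings lie in $0$-classes that are not large. For each remaining string there is a $j<\nu$ such that its $j$-class is large and its $(j+1)$-class is not. Fix a $j$ that serves at least $|S|/(2\nu)$ strings.

A $j$-class splits into at most two $(j+1)$-classes, so it contains at most $2^{2\lambda+1}$ of these strings. The set $P$ of labels of large $j$-classes therefore satisfies
\[
|P|\ \ge\ \frac{|S|}{\nu\,2^{2\lambda+2}}\ \ge\ 2^{\mu+3b},
\]
because $\lambda+b=O(\sqrt\nu\log\nu)$ and $\nu>\nu_0$.

Choose $(s,\pi)\in P$ and $z\in\bits^\lambda$ uniformly and independently. The class labelled $(s,\pi)$ is large. By Fact~\ref{f:ext}, with probability at least $1-\frac1{2\nu}$ we have $z=\Ext'(v,y)$ for some $v$ in that class and some $y$. In that event $s+H(\pi,z)$ belongs to $U=\bigcup_{v\in S}(s(v)+\Gamma(v))$. By Lemma~\ref{l:long}, $s+H(\pi,z)$ is $\frac1{2\nu}$-close to uniform. Hence $|U|\ge(1-1/\nu)2^\mu$.
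\end{proof}

This disperser needs $2^{\nu^{2/3}}$ times as many strings as there are residues. The next lemma lets us spend the surplus on further output bits.

\begin{lemma}\label{l:comp}
For $j=1,2$, let $\Gamma_j$ be a $(\nu,\mu_j,\kappa_j,\epsilon_j)$-shift disperser. Then
\[
\Gamma(v)=\{x_1+2^{\mu_1}x_2\ :\ x_1\in\Gamma_1(v),\ x_2\in\Gamma_2(v)\}
\]
is a $(\nu,\ \mu_1+\mu_2,\ \max\{\kappa_1,\mu_1+\kappa_2\}+1,\ \epsilon_1+\epsilon_2)$-shift disperser.
\end{lemma}

\begin{proof}
Fix $S$ with $|S|\ge2^{\kappa_1}+2^{\mu_1+\kappa_2}$, and fix shifts $s(v)$. For $x\in\Z_{2^{\mu_1}}$, let $S_x$ be the set of $v\in S$ with $x\in s(v)+\Gamma_1(v)$. Call $x$ \emph{heavy} if $|S_x|\ge2^{\kappa_2}$. Delete from $S$ every set $S_x$ for which $x$ is not heavy. At least $2^{\kappa_1}$ strings remain, and their shifted sets contain only heavy residues. So at least a $1-\epsilon_1$ fraction of the residues are heavy.

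Let $x$ be heavy. For each $v\in S_x$ there are $x_1\in\Gamma_1(v)$ and an integer $s'(v)$ with $s(v)+x_1=x+2^{\mu_1}s'(v)$. Then $s(v)+\Gamma(v)$ contains $x+2^{\mu_1}(s'(v)+\Gamma_2(v))$. Apply the property of $\Gamma_2$ to $S_x$ and $s'$. It shows that at least a $1-\epsilon_2$ fraction of the elements of $\Z_{2^{\mu_1+\mu_2}}$ congruent to $x$ modulo $2^{\mu_1}$ are covered. Summing over the heavy $x$ proves the lemma.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{t:disp}.}
We use recursion on $\nu$. If $\nu\le\nu_0$ or $\mu\le2$, let $\Gamma(v)=\Z_{2^\mu}$. This has error $0$ and constant degree. Otherwise put
\[
r=\min\{\mu-2,\lceil\nu^{2/3}\rceil\},\qquad \mu_1=\mu-2-r,\qquad \nu'=\lfloor\nu^{3/4}\rfloor .
\]

First, there is an explicit $(\nu,\mu_1,\mu-2,1/\nu)$-shift disperser $\Gamma_1$. If $\mu_1=0$, take $\Gamma_1(v)=\{0\}$. If $\mu_1>0$, then $r\ge\nu^{2/3}$ and Lemma~\ref{l:stage} provides it.

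Second, apply Fact~\ref{f:exp} with $\kappa=r+1$, where $q$ is the least power of two that is at least $2\nu(r+1)$. The maps $g_y$ have $O(\nu^{2/3}\log\nu)$ output bits, which we pad to $\nu'$ bits. The recursion gives a $(\nu',r,r,\epsilon')$-shift disperser $\Gamma'$. Define
\[
\Gamma_2(v)=\bigcup_y\Gamma'(g_y(v)).
\]
On any $2^{r+1}$ strings, some $g_y$ takes at least $2^r$ distinct values. Give each value the shift of one of its preimages and apply the property of $\Gamma'$. This shows that $\Gamma_2$ is a $(\nu,r,r+1,\epsilon')$-shift disperser.

Lemma~\ref{l:comp} combines $\Gamma_1$ and $\Gamma_2$ into a $(\nu,\mu-2,\mu,\epsilon'+1/\nu)$-shift disperser. Replace each of its sets by its preimage under the reduction $\Z_{2^\mu}\to\Z_{2^{\mu-2}}$. This multiplies the degree by $4$ and gives a $(\nu,\mu,\mu,\epsilon'+1/\nu)$-shift disperser.

One step of the recursion multiplies the degree and the listing time by at most $\nu^{c_1}$, for a constant $c_1$. Since $\nu'\le\nu^{3/4}$, both are $O(\nu^{c_1(1+3/4+(3/4)^2+\cdots)})=O(\nu^{4c_1})$. This is at most $\nu^c$ for a suitable $c$. The values of $\nu$ at which error is added exceed $\nu_0$ and at least halve at every step. So the total error is at most $2/\nu_0\le1/2$.
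\qed

\section{From the disperser to transmission patterns}\label{s:signals}

A \emph{signal} is an infinite binary sequence. An \emph{emission} of a signal plays a prefix of it, one bit per round, beginning in an arbitrary round. A bit $1$ means a transmission. Our algorithms use the construction only through the following theorem.

\begin{theorem}\label{t:signal}
There are positive integers $R_1,R_2,\ldots$ with $R_{i+1}\ge2R_i$ and $R_i=\tO(2^i)$, and signals $\sigma_i(u)$ of period $R_i$, defined whenever $w(u)\le2^i$, with the following properties. The ones in a period of $\sigma_i(u)$ can be listed in time polynomial in $w(u)$ and $i$. Moreover, let $I$ be an interval of $R_i$ rounds, and let $Y\subseteq Z$ be sets of IDs with $w(Z)\le2^i$ and $w(Y)\ge2^{i-4}$. Suppose that
\begin{enumerate}
\item[(a)] the signals emitted during $I$ have the form $\sigma_j(u)$ with $u\in Z$ and $j\le i$, and none of them is emitted twice;
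\item[(b)] every such emission with $j<i$ lasts at most $2R_j$ rounds;
\item[(c)] for every $u\in Y$, an emission of $\sigma_i(u)$ runs throughout $I$.
\end{enumerate}
Then in some round of $I$ exactly one emission transmits, and it is that of $\sigma_i(u)$ for some $u\in Y$.
\end{theorem}

We call $i$ the \emph{level} of $\sigma_i(u)$. Let $c$ be the constant of Theorem~\ref{t:disp} and let $a=c+2$. The parameters of level $i$ are as follows:
\begin{itemize}
\item $r_i$ is the least power of two that is at least $64i$, and $m_i=r_i2^{i-5}$;
\item $\nu_i$ is the least number of the form $2^{2^j}$, with $j\ge4$, that is at least $22i^2$;
\item $p_i$ is the least prime that is at least $\nu_i^{2a}$, so $p_i\le2\nu_i^{2a}$;
\item $F_i=2p_i^2$ and $R_i=2m_iF_i$.
\end{itemize}
The numbers $r_i,\nu_i,p_i,F_i$ are non-decreasing and polynomially bounded in $i$. This gives both claims about $R_i$.

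\paragraph{Nicknames.}
We first replace a long ID by many short names. Let $u$ have size $w\le2^i$, and write it as a $w$-bit string. Apply Fact~\ref{f:exp} with $\nu=w$, $\kappa=i$ and $q=r_iw$. The \emph{level-$i$ nicknames} of $u$ are the $r_iw$ tuples $(i,\log w,y,g_y(u))$. We write the first two entries in unary. Since $\log q\le9i$, a tuple takes at most $2(i+1)+9i(i+1)\le22i^2$ bits, and we pad it to $\nu_i$ bits. Distinct tuples give distinct strings, also across levels.

\begin{lemma}\label{l:nick}
Let $Y\subseteq Z$, with $w(Z)\le2^i$ and $w(Y)\ge2^{i-4}$. Then at least $m_i$ level-$i$ nicknames belong to an ID of $Y$ and to no other ID of $Z$.
\end{lemma}

\begin{proof}
IDs of different sizes share no nickname. Let $Z_w$ consist of the IDs of size $w$ in $Z$, and let $q=r_iw\ge64wi$. There are $q|Z_w|$ pairs formed by an ID of $Z_w$ and one of its nicknames. By Fact~\ref{f:exp}, they involve at least $\frac{63}{64}q|Z_w|$ distinct nicknames. A nickname that occurs in $h\ge2$ pairs contributes $h-1\ge h/2$ to the difference. So at most $q|Z_w|/32$ pairs have a shared nickname. Over all sizes this is at most $r_iw(Z)/32\le m_i$ pairs. The IDs of $Y$ occur in $r_iw(Y)\ge2m_i$ pairs.
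\end{proof}

\paragraph{Bursts.}
Each nickname receives a short pattern from a polynomial code, in the manner of~\cite{KS,AGM}. Let $v=v_1\cdots v_\nu$ be a level-$i$ nickname, with $\nu=\nu_i$ and $p=p_i$. Define
\[
f_v(x)=\Big(x^{\nu+2}+\sum_{j=1}^{\nu}v_jx^j\Big)\bmod p .
\]
A \emph{burst} of $v$ occupies $F_i$ consecutive rounds. It transmits at the $p$ offsets $2px+f_v(x)$, for $0\le x<p$.

\begin{lemma}\label{l:burst}
Let $v$ be a level-$i$ nickname, and let $v'\ne v$ be a nickname of level $j\le i$. A burst of $v$ and a burst of $v'$ transmit together in at most $2\nu_i^a$ rounds, whatever their starting times.
\end{lemma}

\begin{proof}
If $\nu_j<\nu_i$, then $\nu_j^2\le\nu_i$, and the second burst has only $p_j\le2\nu_i^a$ transmissions.

Otherwise both bursts use the same $\nu$ and $p$. Let $\delta$ be the difference of their starting times. A common transmission gives $x$ and $x'$ with
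\[
\delta=2p(x-x')+\big(f_v(x)-f_{v'}(x')\big).
\]
The last term lies strictly between $-p$ and $p$. Hence $\delta$ determines both $d=x-x'$ and $e=f_v(x)-f_{v'}(x')$. So $x$ is a root modulo $p$ of the fixed polynomial $f_v(T)-f_{v'}(T-d)-e$, which has degree at most $\nu+1$. If $d\ne0$, its coefficient of $T^{\nu+1}$ is $(\nu+2)d$. This is non-zero modulo $p$, because $|d|<p$ and $\nu+2<p$. If $d=0$, the polynomial is non-constant because $v\ne v'$. In both cases it has at most $\nu+1\le2\nu^a$ roots.
\end{proof}

\paragraph{Signals.}
Let $\Gamma_i$ be the disperser of Theorem~\ref{t:disp} with $\nu=\nu_i$ and $\mu=\log m_i\le\nu_i$. The signal $\sigma_i(u)$ is divided into \emph{frames} of $F_i$ rounds, numbered $0,1,2,\ldots$. Frame $x$ is the bitwise OR of the bursts of all level-$i$ nicknames $v$ of $u$ for which $x\bmod m_i\in\Gamma_i(v)$.

\medskip
\noindent\textbf{Proof of Theorem~\ref{t:signal}.}
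The signal repeats after $m_iF_i$ rounds, hence also after $R_i$ rounds. Its ones are listed by going through the nicknames, the sets $\Gamma_i(v)$ and the burst offsets. This takes time polynomial in $w(u)$ and $i$.

For the main property, write $m=m_i$, $\nu=\nu_i$ and $F=F_i$. Divide $I$ into \emph{cells} of $F$ rounds, numbered $0,\ldots,2m-1$. Let $S$ be a set of $m$ nicknames provided by Lemma~\ref{l:nick}. For $v\in S$, consider the emission that contains the bursts of $v$. By (c), exactly one of its frames begins in each cell. So there is an integer $s(v)$ such that a burst of $v$ begins in cell $x$ if and only if $x\bmod m\in s(v)+\Gamma_i(v)$. Call a cell $x<m$ \emph{good} if a burst of some $v\in S$ begins in it. By Theorem~\ref{t:disp}, at least $m/2$ cells are good.

Next we count the bursts that meet $I$. A burst cut short by the end of its emission is treated as complete. At each of the $i\le\nu$ levels, the IDs of $Z$ have at most $r_i2^i=32m$ nicknames, counted with multiplicity. At most $4m_j$ frames of a level-$j$ emission meet $I$. This follows from (b) when $j<i$, and from the length of $I$ when $j=i$. So each nickname contributes at most $4\nu^c$ bursts. By (a), at most $128m\nu^{c+1}$ bursts meet $I$.

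A burst lasts at most $F$ rounds, so it meets at most three of the pairs of cells $\{x,x+1\}$. By averaging, there is a good cell $x$ whose pair is met by at most $768\nu^{c+1}$ bursts. Take a burst of some $v\in S$ that begins in cell $x$. It lies inside this pair of cells and is emitted in full. The nickname $v$ occurs in only one emission, so its other bursts lie in other frames and do not overlap this one. By Lemma~\ref{l:burst}, the bursts of other nicknames hit at most
\[
768\nu^{c+1}\cdot2\nu^a=1536\,\nu^{2a-1}<\nu^{2a}\le p_i
\]
of its $p_i$ transmissions, since $\nu\ge2^{16}$. One transmission is therefore left alone.
\qed

\section{A non-adaptive algorithm for known contention}\label{s:known}

In this section the stations are given an integer $W\ge w(X)$. If $k$ and $n$ are known, one can take $W=O(k\log n)$. Let $i$ be the least positive integer with $2^i\ge16(i+1)W$, and put $K=2^{i-2}$.

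A station acts on behalf of a growing number of virtual stations. For $0\le j<2^i$, \emph{copy $j$} of station $u$ is the ID $2^iu+j$. Distinct pairs $(u,j)$ give distinct IDs. All copies of $u$ have the same size, which is at most $2(i+1)w(u)$. Therefore
\begin{equation}\label{e:initial}
\text{one copy of each station of $X$ gives total size at most }2(i+1)W\le K/2 .
\end{equation}
The protocol is Algorithm~\ref{a:known}. A station whose copies have size greater than $2^i$ stays silent. This can happen only if the bound $W$ is wrong.

\begin{algorithm}[ht]
\caption{\Known$(W)$ (executed by a station $u$)}\label{a:known}
\begin{algorithmic}[1]
\For{phase $h=0,1,\ldots,i-1$}
  \State begin emitting $\sigma_i(2^iu+j)$ for each $j<2^h$ whose emission has not yet begun
  \For{$R_i$ rounds}
     \State transmit if at least one of the running emissions has a $1$
     \State switch off if acknowledged
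  \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{t:known}
If $w(X)\le W$, then protocol \Known$(W)$ resolves the contention with latency at most $T(W)=iR_i=\tO(W)$, for all activation times. Station $u$ can compute its whole schedule in time $\tO(W)\cdot w(u)^{O(1)}$.
\end{theorem}

The \emph{load} of a round is the total size of the copies whose signals are being emitted in that round.

\begin{lemma}\label{l:load}
The load never exceeds $K$.
\end{lemma}

\begin{proof}
Suppose that $t+R_i$ is the first round with load greater than $K$, and let $I=[t,t+R_i)$. Rounds before the first start have load $0$. A station in phase $i-1$ runs $2K$ copies, so no station has entered that phase before round $t+R_i$.

A station's number of copies doubles once every $R_i$ rounds. A station that starts after round $t$ has a single copy up to and including round $t+R_i$. Hence, by~\eqref{e:initial}, the set $Z$ of copies that run at some time in $I$ satisfies $w(Z)\le2K+K/2\le2^i$.

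Let $Y$ be the set of copies that run in round $t$ and belong to stations still active in round $t+R_i$. Their emissions run throughout $I$. If $w(Y)\ge K/4=2^{i-4}$, then by Theorem~\ref{t:signal} one of them transmits alone during $I$. Its station is then acknowledged and switches off, contrary to the definition of $Y$. So $w(Y)<K/4$. The load of round $t+R_i$ is thus at most $2w(Y)+K/2<K$, a contradiction.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{t:known}.}
By Lemma~\ref{l:load}, no station enters phase $i-1$. So every station is acknowledged within $iR_i$ rounds. Since $2^i=O(W\log(2W))$, we have $iR_i=\tO(W)$. The schedule is the union of at most $2^i$ emissions, each lasting at most $i$ periods. Theorem~\ref{t:signal} gives the time needed to list it.
\qed

\section{A non-adaptive wake-up algorithm for unknown contention}\label{s:wake}

Now a station knows only its own ID. It goes through the levels in increasing order, as in Algorithm~\ref{a:wake}.

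\begin{algorithm}[ht]
\caption{\Wake\ (executed by a station $u$)}\label{a:wake}
\begin{algorithmic}[1]
\For{phase $i=1,2,3,\ldots$}
  \If{$w(u)\le2^i$}
     \State emit $\sigma_i(u)$ for $2R_i$ rounds
  \Else
     \State stay silent for $2R_i$ rounds
  \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{t:wake}
Let a non-empty finite set $X$ of stations execute \Wake\ with arbitrary starting times. Within $\tO(w(X))$ rounds of the first start, there is a round with exactly one transmitter. The action of station $u$ in its round $t$ is computable in time polynomial in $w(u)$ and $\log t$.
\end{theorem}

Let the first station $u_0$ start in round $0$. Put $t_0=0$ and $t_i=2(R_1+\cdots+R_i)$, so that $t_i\le4R_i$. A station that starts in round $s$ spends the rounds $[s+t_{i-1},s+t_i)$ in phase $i$. Define
\[
Z_i=\{u\in X:\ w(u)\le2^i\text{ and $u$ starts before round }t_i\},\qquad
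Y_i=\{u\in Z_i:\ u\text{ starts by round }R_i\}.
\]
As in the non-constructive analyses~\cite{CGKR,CD}, we look at the first moment at which the arrivals fall behind the elapsed time.

\begin{lemma}\label{l:level}
There is an $i\ge1$ with $2^i\le2w(X)$, $w(Z_i)\le2^i$ and $w(Y_i)\ge2^{i-2}$.
\end{lemma}

\begin{proof}
Let $i_0=\max\{1,\log w(u_0)\}$, and let $i\ge i_0$ be least such that $w(Z_i)\le2^i$. The index $\max\{1,\lceil\log w(X)\rceil\}$ satisfies this condition, so $2^i\le2w(X)$.

If $i\le i_0+1$, then $w(Y_i)\ge w(u_0)\ge2^{i_0-1}\ge2^{i-2}$. If $i\ge i_0+2$, then $w(Z_{i-2})>2^{i-2}$ by minimality. Moreover $Z_{i-2}\subseteq Y_i$, because $t_{i-2}\le4R_{i-2}\le R_i$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{t:wake}.}
Take $i$ from Lemma~\ref{l:level} and let $I=[t_i-R_i,t_i)$. A station $u$ that emits during $I$ has started before round $t_i$. It is in a phase $j\le i$ with $w(u)\le2^j$, so it belongs to $Z_i$. Each signal $\sigma_j(u)$ is emitted once, for $2R_j$ rounds. Every station of $Y_i$ is in phase $i$ throughout $I$. Thus Theorem~\ref{t:signal} applies to $Y_i\subseteq Z_i$. It gives a round with one transmitter before round $t_i\le4R_i=\tO(w(X))$.

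In its round $t$ a station is in a phase of index $O(\log t)$. The bound on the computation time then follows from Theorem~\ref{t:signal}.
\qed

\medskip
A \emph{multi-hop radio network} is a directed graph, unknown to its nodes. A sleeping node is activated either by the adversary or by a round in which exactly one of its in-neighbours transmits. Let every activated node execute \Wake\ without stopping. The reduction below is the standard one~\cite{CGK,CK}, and we include it for completeness.

\begin{corollary}\label{c:multi}
Consider an $n$-node network with IDs at most $n^{O(1)}$ and maximum in-degree $\Delta$. A node at finite distance $D$ from the first activated node is activated within $\min\{n,D\Delta\}\cdot\polylog n$ rounds of the first activation.
\end{corollary}

\begin{proof}
Let $x_0,\ldots,x_D$ be a shortest path from the first node to the given one. For $1\le j\le D$, let $L_j$ be the set of in-neighbours of $x_j$ that are not in-neighbours of any later node of the path. These sets are disjoint and contain at most $\min\{n,D\Delta\}$ nodes in total. Let $\tau_j$ be the earliest starting time in $L_j\cup\cdots\cup L_D$, and let $\tau_{D+1}$ be the starting time of $x_D$. Then $\tau_1$ is the starting time of $x_0$.

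Suppose that $\tau_{j+1}>\tau_j$. Then a node of $L_j$ starts in round $\tau_j$. Apply Theorem~\ref{t:wake} to the nodes of $L_j$ that are ever activated. Exactly one of them transmits in some round $\rho\le\tau_j+|L_j|\polylog n$. If $\tau_{j+1}>\rho$, this node is the only transmitting in-neighbour of $x_j$, so $x_j$ starts by round $\rho+1$. Either $j=D$, or $x_j$ belongs to $L_{j+1}\cup\cdots\cup L_D$. In all cases $\tau_{j+1}\le\rho+1$. Summing over $j$ gives the bound.
\end{proof}

\section{An adaptive algorithm for unknown contention}\label{s:adapt}

A non-adaptive deterministic algorithm cannot deliver all packets with nearly linear latency unless it knows the contention~\cite{DKSdet}. An adaptive one can. We follow the scheme of~\cite{DKS}, which alternates between electing a leader and serving the stations that took part in the election. Besides packets, the stations send the one-bit messages {\tt busy} and {\tt done}. Protocol \Adapt\ has three steps.

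\begin{enumerate}
\item \emph{Waiting.} A new station listens. It leaves this step as soon as it hears {\tt done}, or when its first two rounds have passed without any message.

\item \emph{Election.} The station executes \Wake\ from the beginning. It sends its packet when the schedule says so and listens otherwise. The step ends at the first successful transmission. The sender becomes the \emph{leader}, and the other stations in this step become \emph{members}.

\item \emph{Session.} Control rounds and work rounds now alternate, beginning with a control round. In each control round the leader sends {\tt busy}. The work rounds are used as follows, for $j=1,2,\ldots$. First the remaining members execute \Known$(2^j)$ for $T(2^j)$ work rounds, switching off when acknowledged. Then, in one work round, the leader and all remaining members send {\tt done}. If the leader is acknowledged in that round, it switches off and the session ends.
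\end{enumerate}

\begin{theorem}\label{t:adapt}
Protocol \Adapt\ is explicit and resolves the contention with latency $\tO(w(X))$, for every finite set $X$ and all activation times. Every station switches off within the same bound.
\end{theorem}

\subsection{Analysis}

\begin{lemma}\label{l:session}
During a session only its leader and its members transmit. A session lasts $\tO(w(X))$ rounds and delivers the packets of all its members.
\end{lemma}

\begin{proof}
Let the election succeed in round $\tau$. Every station in Step 2 either sends or hears this message, so it joins the session. Suppose that $\rho>\tau$ is the first round of the session in which some other station begins Step 2. No {\tt done} has been heard since round $\tau$. So this station listened in rounds $\rho-2$ and $\rho-1$ and heard nothing. But one of these two rounds is round $\tau$ or a control round, and in every control round before $\rho$ the leader transmitted alone. This contradiction proves the first claim.

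The work rounds therefore form an undisturbed channel for the members. The message {\tt done} is successful exactly when no member remains. By Theorem~\ref{t:known}, this happens at the latest for $j=J=\max\{1,\lceil\log w(X)\rceil\}$. So the session lasts at most $2\sum_{j=1}^{J}(T(2^j)+1)=\tO(w(X))$ rounds.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{t:adapt}.}
Every successful transmission either opens a session or belongs to one. A station therefore spends at most two rounds plus the length of one session in Step 1. Outside the sessions, the only transmitters are stations in Step 2. All of them began \Wake\ after the previous session, if any, had ended. By Theorem~\ref{t:wake}, Step 2 lasts $\tO(w(X))$ rounds. The leader delivers its packet in the election. By Lemma~\ref{l:session}, the members deliver theirs within $\tO(w(X))$ further rounds, and all of these stations switch off. The protocol is explicit because its two subroutines are.
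\qed

\section{Discussion and open problems}

Theorem~\ref{t:known} also applies to the anonymous stations of~\cite{DKS} when $k$ is known. For a constant $\eta>0$, let each station draw a random ID from a range of size $\Theta(k^{\eta+2})$ that is at least $k^{\eta+2}$. With probability at least $1-k^{-\eta}$ the IDs are distinct, and then the latency is $\tO(k)$. This uses $O(\log k)$ random bits per station. It works even if the adversary sees all of those bits before choosing the activation times.

The main question left open is the size of the polylogarithmic factor. Our exponent depends on the seed length in Fact~\ref{f:ext}, and the recursion and the burst code multiply it further. Can an explicit protocol match the non-constructive latency $O(k\log k\log n)$? To our knowledge, matching the non-constructive bound explicitly is open even in the static scenario.

A second question concerns energy. A station executing \Known\ may transmit $\tO(W)$ times, and we have no better bound on the average. Can nearly linear latency be combined explicitly with a polylogarithmic average number of transmissions?

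Finally, our disperser tolerates translations, which model clocks that start at different times. It would be interesting to construct one that also tolerates dilations, which model clocks that run at different rates.

\end{document}
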